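\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{question}[equation]{Question}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title[Multilinear exponential sums to an arbitrary modulus]{On multilinear exponential sums to an arbitrary modulus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $s_1,\ldots,s_n\in(0,1]$ satisfy $s_1+\ldots+s_n>1$. I show that there is $\tau>0$ with the following property. If $q$ is any large integer, and $\mu_j$ is a probability measure on $\Z/q\Z$ giving mass at most $d^{-s_j}$ to every residue class modulo every divisor $d$ of $q$, then
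\[ \Big|\sum_{x_1,\ldots,x_n} e^{2\pi i x_1\cdots x_n/q}\,\mu_1(x_1)\cdots\mu_n(x_n)\Big|\le q^{-\tau}. \]
The threshold $1$ is sharp. Bourgain reached it for prime $q$ in 2009, while his theorem for general $q$ needs a large, unspecified number of factors. The method also gives the sharp $ABC$ sum-product theorem in $\Z/q\Z$, uniformly in $q$, and a bound for multilinear Kloosterman sums over arbitrary intervals.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Write $\Z_q=\Z/q\Z$ and $e_q(x)=e^{2\pi i x/q}$, and let $A_1,\ldots,A_n\subset\Z_q$, where $n\ge2$. How large do these sets need to be before the sum of $e_q(x_1\cdots x_n)$ over $A_1\times\ldots\times A_n$ must exhibit cancellation? The intervals
\begin{equation}\label{intervals} A_j=\{1,\ldots,\lfloor q^{s_j}/4\rfloor\},\qquad s_1+\ldots+s_n\le1, \end{equation}
are too small: all the products are at most $q/16$, so every term has real part exceeding $\tfrac12$. For prime $q$, Bourgain \cite{Bo09} proved that this example gives the right threshold. If $|A_j|\ge q^{s_j}$ with $s_j>0$ and $s_1+\ldots+s_n>1$, then one saves a power of $q$. He called this the \emph{optimal entropy condition}.

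For composite $q$, size alone is not enough. If $q=r^3$ and $A_1=A_2=A_3=r\Z_q$, then $|A_j|=q^{2/3}$ and all the products vanish. One has to forbid concentration in residue classes. Under such a hypothesis, Bourgain \cite{Bo08} obtained the following result for all moduli. I quote it in the form recorded in \cite[Lemma 1]{BG2}.

\begin{thm}[Bourgain]\label{bourgain} For every $\gamma>0$ there are $\epsilon,\tau,C>0$ and $k\in\N$ with the following property. Let $q$ be arbitrary, and let $A_1,\ldots,A_k\subset\Z_q$ satisfy $|A_j|>q^{\gamma}$ and
\[ |A_j\cap(x+d\Z_q)|<d^{-\gamma}|A_j|,\qquad x\in\Z_q,\ d\mid q,\ d>q^{\epsilon}. \]
Then, for every $a\in\Z_q^{\times}$,
\[ \Big|\sum_{x_1\in A_1}\ldots\sum_{x_k\in A_k}e_q(ax_1\cdots x_k)\Big|<Cq^{-\tau}|A_1|\cdots|A_k|. \]
\end{thm}

The number $k=k(\gamma)$ is not specified, and intervals show that $k\ge1/\gamma$. In the real analogue of Theorem \ref{bourgain}, Bourgain \cite{Bo10} asked for the optimal number of factors, and Orponen, de Saxc\'e and Shmerkin \cite{ODS} showed that any $k>1/\gamma$ works. As far as I know, the problem has remained open for general moduli:

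\begin{question}\label{question} Does Theorem \ref{bourgain} hold for every $k>1/\gamma$? More generally, is the optimal entropy condition sufficient for every modulus?
\end{question}

The main result of this paper is a positive answer. A probability measure $\mu$ on $\Z_q$ is called \emph{$(s,K)$-Frostman} if
\[ \mu(x+d\Z_q)\le Kd^{-s},\qquad x\in\Z_q,\ d\mid q. \]
A non-empty set is $(s,K)$-Frostman if its uniform measure is. The sets in Theorem \ref{bourgain} are $(\gamma,q^{\epsilon})$-Frostman, since this condition is empty for $d\le q^{\epsilon}$.

\begin{thm}\label{main} Let $n\ge2$, and let $s_1,\ldots,s_n\in(0,1]$ satisfy $s_1+\ldots+s_n>1$. There are $\epsilon,\tau>0$ and $q_0\in\N$, depending only on $s_1,\ldots,s_n$, with the following property. Let $q\ge q_0$ be an integer, and let $\mu_j$ be an $(s_j,q^{\epsilon})$-Frostman measure on $\Z_q$ for $1\le j\le n$. Then
\begin{equation}\label{mainIneq} \Big|\sum_{x_1,\ldots,x_n\in\Z_q}e_q(ax_1\cdots x_n)\,\mu_1(x_1)\cdots\mu_n(x_n)\Big|\le q^{-\tau},\qquad a\in\Z_q^{\times}. \end{equation}
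The bound remains valid if the summand is multiplied by $w_1\cdots w_n$, where $w_j\colon\Z_q^n\to\mathbb{C}$ satisfies $|w_j|\le1$ and does not depend on $x_j$.
\end{thm}

\begin{remark} The intervals \eqref{intervals} are $(s_j,O(1))$-Frostman, so the theorem is false when $s_1+\ldots+s_n\le1$. Nothing is assumed about the factorisation of $q$. The proof uses compactness, and it gives no explicit value for $\tau$. \end{remark}

The same method yields the sharp $ABC$ sum-product theorem in $\Z_q$.

\begin{thm}\label{ABC} Let $\beta,\gamma\in(0,1]$ and $0<\alpha<\min\{\beta+\gamma,1\}$. There are $\epsilon>0$ and $q_0\in\N$ with the following property for $q\ge q_0$. Let $A\subset\Z_q$ satisfy $1\le|A|\le q^{\alpha}$, let $B\subset\Z_q$ be a $(\beta,q^{\epsilon})$-Frostman set, and let $\nu$ be a $(\gamma,q^{\epsilon})$-Frostman measure. Then every $c$ outside a set of $\nu$-measure at most $q^{-\epsilon}$ satisfies
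\[ |\{a+cb:(a,b)\in G\}|\ge q^{\epsilon}|A|\quad\text{for all }G\subset A\times B\text{ with }|G|\ge q^{-\epsilon}|A||B|. \]
\end{thm}

Intervals again show that the range of $\alpha$ cannot be enlarged. Here are two arithmetic consequences of Theorem \ref{main}. In the first one, $\bar x$ denotes the inverse of $x$ modulo $q$.

\begin{cor}\label{kloosterman} Let $s_1,\ldots,s_n\in(0,\tfrac13]$ satisfy $s_1+\ldots+s_n>\tfrac12$. There is $\tau>0$ with the following property for all large $q$. Let $I_j$ be any interval of $N_j\ge q^{s_j}$ integers, let $J_j=\{x\in I_j:(x,q)=1\}$, and let $f_j\colon J_j\to\mathbb{C}$ satisfy $|f_j|\le1$. Then, for $a\in\Z_q^{\times}$,
\[ \Big|\sum_{x_1\in J_1}\ldots\sum_{x_n\in J_n}f_1(x_1)\cdots f_n(x_n)e_q(a\bar x_1\cdots\bar x_n)\Big|\le q^{-\tau}N_1\cdots N_n. \]
\end{cor}

\begin{cor}\label{covering} Let $s_1,\ldots,s_n\in(0,1]$ satisfy $s_1+\ldots+s_n>1$. There is $k\in\N$ such that, for every $q\ge1$ and all $(s_j,1)$-Frostman sets $A_j\subset\Z_q$, each element of $\Z_q$ is a sum of $k$ elements of $A_1\cdots A_n$.
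\end{cor}

\begin{proof} Let $\lambda$ be the law of $x_1\cdots x_n$, where the $x_j\in A_j$ are independent and uniform. If $\xi\in\Z_q$ has additive order $d$, then $\hat\lambda(\xi)=\sum_x\lambda(x)e_q(\xi x)$ is a sum of the form \eqref{mainIneq} to the modulus $d$, formed from $(s_j,1)$-Frostman measures. Hence $|\hat\lambda(\xi)|\le d^{-\tau}$ if $d\ge q_0$.

Suppose that $1<d<q_0$, and let $p\mid d$ be prime. An $(s_j,1)$-Frostman measure on $\Z_d$ charges at least two classes modulo $p$. So the product $x_1\cdots x_n$ is not constant modulo $p$, and the sum has absolute value less than $1$. These measures form a compact set, so after decreasing $\tau$ we have $|\hat\lambda(\xi)|\le d^{-\tau}$ for all $d>1$. If $k\tau\ge3$, then $\sum_{\xi\ne0}|\hat\lambda(\xi)|^k\le\sum_{d\ge2}d^{-2}<1$. By Fourier inversion, $\lambda^{*k}$ is positive everywhere. \end{proof}

\subsection{Related work} Exponential sum bounds based on sum-product estimates go back to Bourgain, Glibichuk and Konyagin \cite{BGK} for prime moduli, and to Bourgain and Chang \cite{BC} for moduli with few prime factors. Salehi Golsefidy \cite{SG} and Tang and Zhang \cite{TZ} have extended parts of \cite{Bo08} to quotients of rings of algebraic integers. These papers are not concerned with the optimal number of factors.

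The discretised $ABC$ problem on $\R$ was studied by Orponen \cite{Or}, who obtained expansion for $\alpha<\beta+\gamma-\beta\gamma$. Orponen and Shmerkin \cite{OS} reached the sharp range $\alpha<\min\{\beta+\gamma,1\}$ by using the radial projection theorem of \cite{OSW}, and their work is the main input in \cite{ODS}. Shen \cite{Shen} recently carried the argument of \cite{OS} over to the moduli $p^m$, for a given prime $p$. This is the closest predecessor of Theorem \ref{ABC}. All these proofs work along a linearly ordered family of scales. The divisors of a general $q$ are only partially ordered, and the proof below uses neither radial projections nor Furstenberg set estimates.

For prime $q$, Bourgain and Garaev \cite{BG1} proved Corollary \ref{kloosterman}, among stronger results, with the help of \cite{Bo09}. Their paper \cite{BG2} on general moduli treats intervals starting at $1$.

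\subsection{Comparison to classical bounds} The Cauchy--Schwarz inequality gives \eqref{mainIneq} when $s_i+s_j>1$ for some $i\ne j$. With equal exponents $s$, this requires $s>\tfrac12$, whereas Theorem \ref{main} requires $s>1/n$. So the first new case is $n=3$ and $\tfrac13<s\le\tfrac12$. For prime $q$, sharper quantitative tools exist, notably Lewko's Szemer\'edi--Trotter theorem \cite{Le}, but they concern fields.

\subsection{Paper outline and proof sketch} The logical order is
\[ \text{Theorem \ref{groups}}\ \Longrightarrow\ \text{Theorem \ref{nonconc}}\ \Longrightarrow\ \text{Theorem \ref{flatten}}\ \Longrightarrow\ \text{Theorem \ref{main}}. \]
These implications are established in Section \ref{s:reductions}, and Theorem \ref{groups} is proved in Section \ref{s:core}. Section \ref{s:applications} contains the proofs of Theorem \ref{ABC} and Corollary \ref{kloosterman}.

The plan comes from \cite{Or}, and it has two parts. First, a counterexample can be replaced by iterated sumsets which have stopped growing, so one may assume small doubling. Second, one looks for scales on which the large set has little branching, and there an elementary estimate of Kaufman \cite{Ka} becomes effective. The first part leads to three additive approximate groups $A,B,W$, where $A$ and $B$ have Frostman exponents $s$ and $t$, and roughly $AB\subset W$. The task is to show that $|W|$ is at least about $q^{\min\{s+t,1\}}$.

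The expression $\beta+\gamma-\beta\gamma$ in \cite{Or} is the one in Schnirelmann's inequality for the density of a sumset. Mann \cite{Ma} improved that inequality to $\min\{\beta+\gamma,1\}$, and Dyson \cite{Dy} reproved this with his $e$-transform. A version of the transform for products of vector spaces appears in the work of Hou, Leung and Xiang \cite{HLX}. I apply it to approximate groups. For $a\in A$ and $b\in B$, put
\[ A'=bA+aB\quad\text{and}\quad B'=\{y\in B:ay\in bA\}. \]
Then $|A'||B'|\approx|A||B|$, and roughly $A'B'\subset bW$. Theorem \ref{bourgain} prevents $A'$ from being as small as $A$. So the transform moves size from the second group to the first, and this cannot go on forever.

The difficulty is that the Frostman conditions may be lost. For instance, $B'$ might lie in a small ideal. Let $\rho$ be the largest dimension that $A'$ has inside an ideal. I use Kaufman's estimate to show that $B'$ typically has Frostman exponent $s+t-\rho$. As in \cite{OSW}, the directions of projection are those spanned by the set being projected. On the other hand, the part of $A'$ inside an extremal ideal has Frostman exponent almost $\rho$. After passing to that ideal, the sum of the two exponents is therefore still $s+t$, and the transform can be repeated.

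\section{Notation and preliminaries}

\subsection{Asymptotic notation} Except in statements with explicit constants, all objects depend on a suppressed index, along which $q\to\infty$. Exponents such as $s,t,h$ are fixed. We write $f\lesssim g$ if $f\le q^{o(1)}g$, and $f\approx g$ if $f\lesssim g\lesssim f$. If an estimate involves a parameter, such as a divisor of $q$ or an element of a set, then the $o(1)$ is uniform in that parameter. The \emph{divisor bound} says that $q$ has $\lesssim1$ divisors. A measure or a set is \emph{$s$-Frostman} if it is $(s,q^{o(1)})$-Frostman.

The arguments are by contradiction, so we may pass to subsequences. We will also use the following \emph{diagonal principle}. Suppose that for each $k\in\N$ we have a sequence of objects obeying a fixed finite list of ``$\lesssim$'' estimates, with exponents that converge as $k\to\infty$. From the $k$th sequence, select a term for which $q\ge k$ and all the $o(1)$'s are at most $1/k$. The selected terms obey the list with the limiting exponents. If all the sequences are indexed by subsequences of one given sequence, the same can be arranged for the new one.

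For a measure $\mu$ on $\Z_q$, write $\hat\mu(\xi)=\sum_x\mu(x)e_q(\xi x)$, $\mu^-(x)=\mu(-x)$ and $\|\mu\|_2^2=\sum_x\mu(x)^2$. The law of $xy$ under $\mu\times\nu$ is $\mu\boxtimes\nu$. The Frostman property is preserved by additive convolution with a probability measure, by multiplication by a unit, and by reduction modulo a divisor.

For $X\subset\Z_q$ and $d\mid q$, let $|X|_d$ be the number of classes modulo $d$ which meet $X$. The $k$-fold sumset is $X^{(k)}$, while $cX=\{cx:x\in X\}$. For $m\mid q$, let $\mathcal I_m=(q/m)\Z_q$ be the ideal with $m$ elements.

Multiplication by $x\in\Z_q$ is $(x,q)$-to-one. We call $x$ a \emph{near-unit} if $(x,q)\lesssim1$. If $\mu$ is $s$-Frostman with $s>0$, then $\mu\{x:(x,q)>M\}\lesssim M^{-s}$ by the divisor bound. Hence at least half of the mass of $\mu$ is carried by near-units.

\subsection{Approximate groups} For subsets of $\Z_q$ or $\Z_q^2$, write $X\prec Y$ if $X$ can be covered by $\lesssim1$ translates of $Y$. This relation is transitive, and it respects sums and homomorphisms.

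\begin{definition} An \emph{approximate group} is a set $H$ with $0\in H=-H$ and $H+H\prec H$. A \emph{bulk} of $H$ is a set $X$ with $X\prec H$ and $|X|\gtrsim|H|$. \end{definition}

Sums, Cartesian products and homomorphic images of approximate groups are approximate groups. Ruzsa's covering lemma \cite[Lemma 2.14]{TV} states that a set $Y$ can be covered by $|Y+X|/|X|$ translates of $X-X$.

\begin{lemma}\label{basic} Let $H,L$ be approximate groups, and let $\varphi$ be a homomorphism of the ambient group.
\begin{itemize}
\item[(a)] If $X\prec H$ and $X\prec L$, then $X\prec H^{(2)}\cap L^{(2)}$. In particular, $H^{(2)}\cap L^{(2)}$ is an approximate group.
\item[(b)] If $X$ is a bulk of $H$, then $H\prec X-X$.
\item[(c)] We have $|H^{(2)}\cap\ker\varphi|\approx|H|/|\varphi(H)|$. If $X\prec H$, then every fibre of $\varphi|_X$ has $\lesssim|H|/|\varphi(H)|$ elements. Consequently, $\varphi$ maps bulks of $H$ to bulks of $\varphi(H)$.
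\end{itemize}
\end{lemma}

\begin{proof} If $x$ lies in $(y+H)\cap(z+L)$, then this intersection is contained in $x+(H^{(2)}\cap L^{(2)})$. This proves (a). Part (b) is Ruzsa's covering lemma, since $|H+X|\lesssim|X|$.

For (c), let $N=H^{(2)}\cap\ker\varphi$. Every fibre of $\varphi$ on a translate of $H$ can be translated into $N$, so it has at most $|N|$ elements. In particular, $|H|\le|N||\varphi(H)|$. Conversely, choose one point from each fibre of $\varphi|_H$ and add $N$ to it. The resulting sets are disjoint, so $|N||\varphi(H)|\le|H^{(3)}|\lesssim|H|$. \end{proof}

By (c), an approximate group $H\subset\Z_q$ is $s$-Frostman if and only if $|H|_d\gtrsim d^s$ for all $d\mid q$. In that case all its bulks are $s$-Frostman. The criterion applies, in particular, if $\mu(H)\gtrsim1$ for some $s$-Frostman measure $\mu$. We also define
\[ \theta_H(m):=\frac{|H|}{|H|_{q/m}}\approx|H^{(2)}\cap\mathcal I_m|,\qquad m\mid q. \]
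Note that $\theta_H(m)\le m$ and $\theta_H(q)=|H|$. We say that $H$ is \emph{$h$-Katz--Tao} if $\theta_H(m)\lesssim m^h$ for all $m\mid q$. By (c), every $X\prec H$ then satisfies $|X\cap\mathcal I_m|\lesssim m^h$. So the Katz--Tao property passes to approximate groups $L\prec H$.

Finally, we need the weighted Balog--Szemer\'edi--Gowers theorem; see \cite[Section 1.4]{Tao}. In our notation it reads as follows.

\begin{lemma}\label{BSG} Let $\lambda$ be a symmetric probability measure on $\Z_q$ with $\|\lambda*\lambda\|_2\gtrsim\|\lambda\|_2$. Then there are an approximate group $W$ and a point $w\in\Z_q$ such that $|W|\lesssim\|\lambda\|_2^{-2}$ and $\lambda(w+W)\gtrsim1$. \end{lemma}

\section{Three reductions}\label{s:reductions}

\subsection{Reduction to two factors} The first two reductions follow the scheme of \cite{Bo09,ODS}. We begin by deriving Theorem \ref{main} from a moment bound for a single product.

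\begin{thm}\label{flatten} Let $s,t\in(0,1]$ and $0<u<\min\{s+t,1\}$. There are $k,q_0\in\N$ and $\epsilon>0$ such that, if $q\ge q_0$, $\mu$ is $(s,q^{\epsilon})$-Frostman and $\nu$ is $(t,q^{\epsilon})$-Frostman, then
\[ \sum_{\xi\in\Z_q}|\widehat{\mu\boxtimes\nu}(\xi)|^{2k}\le q^{1-u}. \]
\end{thm}

\begin{proof}[Proof of Theorem \ref{main} assuming Theorem \ref{flatten}] Replacing $\mu_1$ by a dilate, we may assume that $a=1$. Denote the unweighted sum by $T(\mu_1,\ldots,\mu_n)$, and the weighted sum by $T_w$. One application of Cauchy--Schwarz in each variable removes the weights:
\begin{equation}\label{box} |T_w(\mu_1,\ldots,\mu_n)|^{2^n}\le T(\mu_1*\mu_1^-,\ldots,\mu_n*\mu_n^-). \end{equation}
So it suffices to bound $T$, and we do this by induction on $n$. For $n=2$, Parseval's identity gives
\[ |T(\mu_1,\mu_2)|\le q^{1/2}\|\mu_1\|_2\|\mu_2\|_2\le q^{\epsilon+(1-s_1-s_2)/2}. \]

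Let $n\ge3$. Choose $0<u<\min\{s_1+s_2,1\}$ with $u+s_3+\ldots+s_n>1$, and let $\eta$ be the value of ``$\epsilon$'' given by the inductive hypothesis for $(u,s_3,\ldots,s_n)$. Let $k$ be given by Theorem \ref{flatten} for $(s_1,s_2,u)$. Put $\lambda=\mu_1\boxtimes\mu_2$ and $\Lambda=(\lambda*\lambda^-)^{*k}$.

We claim that $\Lambda$ is $(u,q^{\eta})$-Frostman if $\epsilon\le\eta$ is small enough and $q$ is large. Divisors $d<q^{\eta}$ impose no condition. If $d\ge q^{\eta}$, the reductions of $\mu_1,\mu_2$ modulo $d$ have Frostman constant at most $d^{\epsilon/\eta}$. Let $\lambda_d$ be the reduction of $\lambda$. Fourier inversion and Theorem \ref{flatten}, both in $\Z_d$, give
\[ \Lambda(x+d\Z_q)\le d^{-1}\sum_{\xi\in\Z_d}|\hat\lambda_d(\xi)|^{2k}\le d^{-u}, \]
as claimed. By Jensen's inequality,
\[ |T(\mu_1,\ldots,\mu_n)|^{2k}\le\E_{x_3,\ldots,x_n}|\hat\lambda(x_3\cdots x_n)|^{2k}=T(\Lambda,\mu_3,\ldots,\mu_n), \]
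and the inductive hypothesis applies to the right-hand side. \end{proof}

\subsection{Reduction to non-concentration on approximate groups}

\begin{thm}\label{nonconc} Let $s,t\in(0,1]$, let $\mu$ be $s$-Frostman, and let $\nu$ be $t$-Frostman. If $W$ is an approximate group and $(\mu\boxtimes\nu)(w+W)\gtrsim1$ for some $w$, then $|W|\gtrsim q^{\min\{s+t,1\}}$. \end{thm}

\begin{proof}[Proof of Theorem \ref{flatten} assuming Theorem \ref{nonconc}] If Theorem \ref{flatten} is false, then for each $i\in\N$ it has a counterexample with $k=2^{i+1}$, $\epsilon=1/i$ and $q\ge i$. Put $\lambda=\mu\boxtimes\nu$ and $\lambda_j=(\lambda*\lambda^-)^{*2^j}$. By Parseval's identity,
\[ q^{-u}<\|\lambda_j\|_2^2\le1,\qquad 0\le j\le i. \]
Hence some $j<i$ satisfies $\|\lambda_j*\lambda_j\|_2\ge q^{-1/i}\|\lambda_j\|_2$. Lemma \ref{BSG} gives an approximate group $W$ with $|W|\lesssim q^u$, a translate of which has $\lambda_j$-measure $\gtrsim1$. Since $\lambda_j$ is an average of translates of $\lambda$, some translate of $W$ has $\lambda$-measure $\gtrsim1$. This contradicts Theorem \ref{nonconc}. \end{proof}

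\subsection{Reduction to the case where all the sets are approximate groups}

\begin{definition} Let $A,B,W\subset\Z_q$ be approximate groups. We say that $W$ \emph{absorbs} $(A,B)$ if $B$ has a bulk $B_0$ such that $bA\prec W$ for all $b\in B_0$. \end{definition}

\begin{thm}\label{groups} Let $s,t\in(0,1]$. Let $A,B,W\subset\Z_q$ be approximate groups such that $A$ is $s$-Frostman, $B$ is $t$-Frostman, and $W$ absorbs $(A,B)$. Then $|W|\gtrsim q^{\min\{s+t,1\}}$. \end{thm}

\begin{proof}[Proof of Theorem \ref{nonconc} assuming Theorem \ref{groups}] Pass to a subsequence along which the conclusion fails by a fixed power of $q$. For each $y$,
\[ (\mu*\mu^-)\{x:xy\in W^{(2)}\}\ge\mu\{x:xy\in w+W\}^2. \]
So, after replacing $\mu$ by $\mu*\mu^-$ and $W$ by $W^{(2)}$, we may assume that $\delta:=(\mu\boxtimes\nu)(W)\gtrsim1$. The set
\[ X:=\{x:\nu\{y:xy\in W\}\ge\delta/2\} \]
satisfies $\mu(X)\ge\delta/2$.

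We first construct $A$. Let $\alpha$ be the infimum of the exponents for which, along some subsequence, there is an approximate group $A$ with $\mu(A\cap X)\gtrsim1$ and $|A|\lesssim q^{\alpha}$. The group $\Z_q$ qualifies with exponent $1$. By the diagonal principle the infimum is attained, and we fix a minimiser $A$. It is $s$-Frostman, because $\mu(A)\gtrsim1$. By Fubini's theorem, the set
\[ Y:=\{y:\mu\{x\in A\cap X:xy\in W\}\ge\tfrac{\delta}{4}\mu(A\cap X)\} \]
satisfies $\nu(Y)\ge\delta/4$. For $y\in Y$, put
\[ A_y:=\{x\in A^{(2)}:xy\in W^{(2)}\}. \]
This is a projection of the intersection of $(A\times W)^{(2)}$ with the subgroup $\{(x,xy):x\in\Z_q\}$, so it is an approximate group by Lemma \ref{basic}(a). Also $\mu(A_y\cap X)\gtrsim1$. The minimality of $\alpha$ forces $|A_y|\gtrsim q^{\alpha}\gtrsim|A|$. This is uniform in $y\in Y$, as one sees by choosing the worst $y$ for each $q$. Thus $A_y$ is a bulk of $A$, and
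\[ yA\prec y(A_y-A_y)\subset W^{(4)}\prec W,\qquad y\in Y. \]

We next construct $B$ by the iterated sumset device of \cite{Or}. Consider the symmetric sets $S\supset Y\cup\{0\}$, defined along subsequences, such that $yA\prec W$ for all $y\in S$. One such set is $Y\cup(-Y)\cup\{0\}$, and if $S$ is such a set, then so is $S^{(5)}$. By the diagonal principle, we can choose $S$ with $|S|\gtrsim q^{\beta}$ and $\beta$ as large as possible. Then $|S^{(5)}|\lesssim|S|$, so $S^{(4)}\prec S^{(2)}$ by Ruzsa's covering lemma. Hence $B:=S^{(2)}$ is an approximate group. It is $t$-Frostman, because $\nu(B)\gtrsim1$, and $bA\prec W$ for all $b\in B$. Theorem \ref{groups} now gives a contradiction. \end{proof}

\section{Proof of Theorem \ref{groups}}\label{s:core}

\subsection{Preliminaries} Absorption is symmetric.

\begin{lemma}\label{symmetry} If $W$ absorbs $(A,B)$, then $W$ absorbs $(B,A)$. \end{lemma}

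\begin{proof} Let $B_0$ be as in the definition. For $b\in B_0$, some translate of $W$ contains $ab$ for $\gtrsim|A|$ elements $a\in A$. Taking differences, we find that
\begin{equation}\label{differences} |\{a\in A^{(2)}:ab\in W^{(2)}\}|\gtrsim|A|. \end{equation}
By double counting, there is $A_0\subset A^{(2)}$ with $|A_0|\gtrsim|A|$ such that, for each $a\in A_0$, the set $B_a=\{b\in B_0:ab\in W^{(2)}\}$ has $\gtrsim|B|$ elements. Then $B_a$ is a bulk of $B$, so $aB\prec a(B_a-B_a)\subset W^{(4)}\prec W$. \end{proof}

\subsection{Applying Bourgain's theorem} We need Theorem \ref{bourgain} for measures.

\begin{lemma}\label{measures} For every $t>0$ there are $k\in\N$ and $\tau>0$ such that, if $\mu$ is $t$-Frostman and $q$ is large, then $|\widehat{\mu^{\boxtimes k}}(a)|\le q^{-\tau}$ for all $a\in\Z_q^{\times}$. \end{lemma}

\begin{proof} Take $\epsilon<1$ and $k$ from Theorem \ref{bourgain} with $\gamma=t/2$, and put $\delta=q^{-\epsilon t/4}$. With $L_v=\{x:\mu(x)>v\}$, we have $\mu=\int_0^1\mathbf 1_{L_v}\,dv$. This expresses $\mu$ as an average of the uniform measures on the sets $L_v$. The levels with $v|L_v|<\delta$ have total weight at most $\int_0^1\min\{q,\delta/v\}\,dv\lesssim\delta$. For the other levels, the uniform measure on $L_v$ is at most $\mu/\delta$, so $L_v$ satisfies the hypotheses of Theorem \ref{bourgain} when $q$ is large. Expand the $k$-fold sum and apply that theorem to the terms with no level of the first kind. \end{proof}

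The next proposition is the only place where Theorem \ref{bourgain} is used.

\begin{proposition}\label{growth} Let $0<s<1$ and $t>0$. There are no approximate groups $A,B,W$ such that $A$ is $s$-Frostman, $B$ is $t$-Frostman, $W$ absorbs $(A,B)$, and $|W|\lesssim|A|\lesssim q^s$. \end{proposition}

\begin{proof} Suppose that such groups exist. By the divisor bound, we may assume that all elements of the bulk $B_0$ satisfy $(b,q)=g$ for a single $g\lesssim1$. Write $b=gu_b$ with $u_b\in\Z_q^{\times}$, and fix $b'\in B_0$. The set $b'A$ is a bulk of $W$, so $bA\prec W\prec b'A$ for all $b\in B_0$. The kernel of multiplication by $g$ has $\lesssim1$ elements, and therefore $u_bA\prec u_{b'}A$. In other words,
\[ uA\prec A,\qquad u\in U:=\{u_bu_{b'}^{-1}:b\in B_0\}. \]
The set $U$ is $t$-Frostman, because the class of $u_b$ modulo $d$ determines that of $b$.

Fix $0<\eta<\min\{s,1-s\}$. Let $k,\tau$ be given by Lemma \ref{measures}, and let $\lambda$ be the law of a product of $k$ independent uniform elements of $U$. If $\xi$ has additive order $d\ge q^{\eta}$, then Lemma \ref{measures} in $\Z_d$ gives $|\hat\lambda(\xi)|\le q^{-\eta\tau}$. There are $\lesssim q^{\eta}$ other frequencies. So, for a large fixed $\ell$, we have $\|\lambda^{*\ell}\|_2^2\lesssim q^{\eta-1}$. The support $Y$ of $\lambda^{*\ell}$ thus satisfies $|Y|\gtrsim q^{1-\eta}$.

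The property $xA\prec A$ is preserved by sums and products of two elements, so it holds for all $x\in Y$. As in \eqref{differences}, it follows that
\[ |\{(x,a)\in\Z_q\times A^{(2)}:xa\in A^{(2)}\}|\gtrsim q^{1-\eta}|A|. \]
On the other hand, $|A^{(2)}\cap m\Z_q|\lesssim m^{-s}|A|$ for $m\mid q$. This bounds the number of $a\in A^{(2)}$ with $(a,q)=m$, and each such $a$ admits exactly $m|A^{(2)}\cap m\Z_q|$ values of $x$. The number of pairs is therefore
\[ \lesssim|A|^2\max_{m\mid q}m^{1-2s}\lesssim q^{\max\{s,1-s\}}|A|. \]
The two bounds contradict the choice of $\eta$. \end{proof}

\subsection{Choosing an extremal counterexample} Assume from now on that Theorem \ref{groups} is false. Along a subsequence, $|W|\le q^{h-c}$ for some $0<h<\min\{s+t,1\}$ and $c>0$. We first move to a modulus for which $W$ has little branching in every ideal.

Let $d\mid q$ minimise $|W|_d\,d^{-h}$. The minimum is at most $q^{-c}$, so $d\ge q^c$, and $q^{o(1)}=d^{o(1)}$. Minimality gives $|W|_d/|W|_{d/m}\le m^h$ for all $m\mid d$. Hence the reduction of $W$ modulo $d$ is $h$-Katz--Tao. The Frostman conditions survive the reduction, and so does absorption, by Lemma \ref{basic}(c).

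Fix $h$ and $\sigma:=s+t>h$. Call a pair $(s',t')$ of positive numbers \emph{attained} if, along some sequence of moduli tending to infinity, there are approximate groups $A,B,W$ such that
\begin{equation}\label{config} \begin{gathered} A\text{ is $s'$-Frostman},\qquad B\text{ is $t'$-Frostman},\\ W\text{ is $h$-Katz--Tao},\qquad W\text{ absorbs }(A,B). \end{gathered} \end{equation}
We have just shown that $(s,t)$ is attained. By the diagonal principle, the attained pairs form a closed subset of $(0,\infty)^2$. Every attained pair has $s'\le h$. Indeed, $B_0$ contains a near-unit $b$, and $q^{s'}\lesssim|bA|\lesssim|W|\lesssim q^h$.

It follows that there is a largest $s'\in[s,h]$ for which $(s',\sigma-s')$ is attained. We rename this pair $(s,t)$, and fix corresponding groups $A,B,W$. Thus $0<s\le h<1$ and $t=\sigma-s>0$. Our goal is to find $\rho\in(s,h]$ such that $(\rho,\sigma-\rho)$ is attained.

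\subsection{The transform} By Lemma \ref{symmetry}, there are bulks $A_0$ of $A$ and $B_0$ of $B$ such that
\begin{equation}\label{bothSides} aB\prec W\quad\text{and}\quad bA\prec W,\qquad a\in A_0,\ b\in B_0. \end{equation}
We may assume that both bulks consist of near-units. Put $P=A\times B$. For $p=(a_p,b_p)\in A_0\times B_0$, define $\pi_p(x,y)=b_px-a_py$, and let
\[ A_p:=\pi_p(P)=b_pA+a_pB,\qquad Z_p:=P^{(2)}\cap\ker\pi_p,\qquad W_p:=b_pW. \]
Let $B_p$ be the projection of $Z_p$ to the second coordinate. All these sets are approximate groups, uniformly in $p$.

\begin{lemma}\label{transform} For $p\in A_0\times B_0$, the groups $A_p$ and $W_p$ are $h$-Katz--Tao, $|A_p||B_p|\approx|P|$, and $W_p$ absorbs $(A_p,B_p)$. \end{lemma}

\begin{proof} By \eqref{bothSides}, $A_p\prec W$, so $A_p$ is $h$-Katz--Tao. The same holds for $W_p$, since $|W_p|\le|W|$ and $|W_p|_d\ge|W|_d/(b_p,q)$. The projection from $Z_p$ to $B_p$ is at most $(b_p,q)$-to-one. Hence $|B_p|\approx|Z_p|\approx|P|/|A_p|$ by Lemma \ref{basic}(c).

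By the same lemma, $\pi_p(A_0\times B_0)$ is a bulk of $A_p$. Let $x=b_pa-a_pb$ be one of its elements, with $a\in A_0$ and $b\in B_0$. If $y\in B_p$, then $y\in B^{(2)}$ and $a_py\in b_pA^{(2)}$. Therefore
\[ xy=b_p(ay)-b(a_py)\in b_p\big(aB^{(2)}+bA^{(2)}\big). \]
By \eqref{bothSides}, this shows that $xB_p\prec W_p$. So $W_p$ absorbs $(B_p,A_p)$, and Lemma \ref{symmetry} finishes the proof. \end{proof}

Let $\rho$ be the infimum of the numbers $r\ge0$ with the following property: along some subsequence, there is a set $E\subset A_0\times B_0$ with $|E|\gtrsim|P|$ such that $A_p$ is $r$-Katz--Tao, uniformly for $p\in E$. Then $\rho\le h$, and the infimum is attained by the diagonal principle. Fix a corresponding subsequence and set $E$. By dyadic pigeonholing, we may assume that $|A_p|\approx M$ for all $p\in E$, with $M$ independent of $p$. Since $b_pA\subset A_p$,
\begin{equation}\label{sizes} q^s\lesssim|A|\lesssim M\lesssim q^{\rho}. \end{equation}

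\begin{lemma}\label{strict} We have $\rho>s$. \end{lemma}

\begin{proof} Otherwise \eqref{sizes} gives $|A|\approx M\approx q^s$. Choose $b$ such that $X=\{a:(a,b)\in E\}$ has $\gtrsim|A|$ elements. For $a\in X$ and $p=(a,b)$, the set $bA$ is a bulk of $A_p$. Hence $aB\subset A_p\prec bA$. This means that $bA$ absorbs $(B,A)$, and therefore also $(A,B)$. Since $|bA|\le|A|$, this contradicts Proposition \ref{growth}. \end{proof}

\subsection{An elementary projection estimate} We now show that $B_p$ is typically not concentrated. Recall that $\rho\le h<\sigma$.

\begin{lemma}\label{kaufman} There is $E'\subset E$ with $|E'|\ge|E|/2$ such that $B_p$ is $(\sigma-\rho)$-Frostman for all $p\in E'$. \end{lemma}

\begin{proof} For $z=(x,y)\in\Z_q^2$, write $m(z)=\gcd(x,y,q)$. For $m\mid q$, put
\[ N_m(p):=|\{z\in P^{(4)}:\pi_p(z)=0\text{ and }m(z)=m\}|. \]
We estimate $\sum_{p\in E}N_m(p)$ by summing over $z$ first. By Lemma \ref{basic}(c) and the Frostman conditions,
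\begin{equation}\label{countZ} |\{z\in P^{(4)}:m(z)=m\}|\lesssim\frac{|P|}{|A|_m|B|_m}\lesssim m^{-\sigma}|P|. \end{equation}

Fix $z=(x,y)$ with $m(z)=m$, and suppose that $\pi_{p'}(z)=0$ for some $p'=(a',b')\in E$. If $p=(a,b)\in E$ also satisfies $\pi_p(z)=0$, then $bx=ay$ and $b'x=a'y$. These equations imply that
\[ (b'a-a'b)x=0=(b'a-a'b)y. \]
The annihilator of $z$ is $(q/m)\Z_q$, so $\pi_{p'}(p)\equiv0\pmod{q/m}$. Apply Lemma \ref{basic}(c) to the homomorphism $\pi_{p'}$ followed by reduction modulo $q/m$. Since $E\prec P$, and $A_{p'}$ is $\rho$-Katz--Tao, we obtain
\begin{equation}\label{countP} |\{p\in E:\pi_p(z)=0\}|\lesssim\frac{|P|}{|A_{p'}|_{q/m}}=\frac{|P|\,\theta_{A_{p'}}(m)}{|A_{p'}|}\lesssim\frac{m^{\rho}|P|}{M}. \end{equation}

By \eqref{countZ} and \eqref{countP}, the average of $N_m$ over $E$ is $\lesssim m^{\rho-\sigma}|P|/M$. Markov's inequality and the divisor bound give a set $E'$, containing at least half of $E$, such that
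\begin{equation}\label{Nm} N_m(p)\lesssim m^{\rho-\sigma}|P|/M\approx m^{\rho-\sigma}|B_p|,\qquad p\in E',\ m\mid q. \end{equation}

Let $p\in E'$ and $d\mid q$. Every $y\in B_p^{(2)}\cap d\Z_q$ is the second coordinate of some $z=(x,y)\in P^{(4)}$ with $b_px=a_py$. Then $x$ is divisible by $d/(b_p,d)$, so $m(z)\ge d/(b_p,d)\gtrsim d$. Summing \eqref{Nm} over these values of $m(z)$ gives
\[ |B_p^{(2)}\cap d\Z_q|\lesssim d^{\rho-\sigma}|B_p|. \]
The intersection of $B_p$ with any class modulo $d$ can be translated into $B_p^{(2)}\cap d\Z_q$, so the lemma follows. \end{proof}

\subsection{Final rescaling argument} Fix $r\in(s,\rho)$. By the definition of $\rho$, the groups $A_p$ with $p\in E'$ are not uniformly $r$-Katz--Tao. So, along a subsequence, there are $c>0$ and $p\in E'$ such that
\[ \max_{m\mid q}\theta_{A_p}(m)\,m^{-r}\ge q^c. \]
Let $m$ attain the maximum. Then $m\ge\theta_{A_p}(m)\ge q^c$, so $m\to\infty$ and $q^{o(1)}=m^{o(1)}$. Let $\iota\colon\Z_m\to\mathcal I_m$ be the additive isomorphism $\iota(x)=(q/m)x$. It satisfies $\iota(yx)=y\iota(x)$ for integers $y$. Define
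\[ \tilde A:=\iota^{-1}(A_p^{(2)}\cap\mathcal I_m),\qquad\tilde B:=B_p\bmod m,\qquad\tilde W:=\iota^{-1}(W_p^{(2)}\cap\mathcal I_m). \]
These are approximate groups in $\Z_m$ by Lemma \ref{basic}(a). We verify \eqref{config} for the pair $(r,\sigma-\rho)$.

\emph{The group $\tilde A$ is $r$-Frostman.} Let $d\mid m$. Inside some class modulo $q/m$, the set $A_p$ meets at least $|A_p|_{dq/m}/|A_p|_{q/m}$ classes modulo $dq/m$. Taking differences, and using the maximality of $m$, we get
\[ |\tilde A|_d\ge\frac{|A_p|_{dq/m}}{|A_p|_{q/m}}=\frac{\theta_{A_p}(m)}{\theta_{A_p}(m/d)}\ge d^r. \]

\emph{The group $\tilde B$ is $(\sigma-\rho)$-Frostman.} This follows from Lemma \ref{kaufman}, since $|\tilde B|_d=|B_p|_d$ for $d\mid m$.

\emph{The group $\tilde W$ is $h$-Katz--Tao.} For $d\mid m$, the map $\iota$ sends the intersection of $\tilde W^{(2)}$ with the $d$-element ideal of $\Z_m$ into $W_p^{(4)}\cap\mathcal I_d$. The latter set has $\lesssim d^h$ elements by Lemma \ref{transform}.

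\emph{The group $\tilde W$ absorbs $(\tilde A,\tilde B)$.} By Lemma \ref{transform}, $B_p$ has a bulk $Y$ with $yA_p\prec W_p$ for $y\in Y$. For such $y$, we have $\iota(y\tilde A)\prec W_p$ and $\iota(y\tilde A)\subset\mathcal I_m$. Lemma \ref{basic}(a) gives $\iota(y\tilde A)\prec\iota(\tilde W)$. Only translates by elements of $\mathcal I_m$ are relevant in this covering, so $y\tilde A\prec\tilde W$. Finally, $Y\bmod m$ is a bulk of $\tilde B$ by Lemma \ref{basic}(c).

We have shown that $(r,\sigma-\rho)$ is attained for every $r\in(s,\rho)$. The set of attained pairs is closed, so $(\rho,\sigma-\rho)$ is attained. Since $s<\rho\le h$, this contradicts the maximality of $s$. Theorem \ref{groups} is proved, and with it Theorems \ref{nonconc}, \ref{flatten} and \ref{main}. \qed

\section{Sum-product estimates and Kloosterman sums}\label{s:applications}

\subsection{Proof of Theorem \ref{ABC}} Let $\mu$ be the uniform measure on $B$, and put $\lambda=(\mu*\mu^-)\boxtimes\nu$. Then $\hat\lambda(\xi)=\sum_c\nu(c)|\hat\mu(c\xi)|^2$. Fix $u$ with $\alpha<u<\min\{\beta+\gamma,1\}$. By Theorem \ref{flatten}, there is $k$ such that $\sum_{\xi}\hat\lambda(\xi)^{2k}\le q^{1-u}$ whenever $\epsilon$ is small and $q$ is large.

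The weights $\omega(\xi)=|\hat{\mathbf 1}_A(\xi)|^2/(q|A|)$ sum to $1$, and each is at most $|A|/q$. The number of solutions to $a+cb=a'+cb'$, with $a,a'\in A$ and $b,b'\in B$, equals
\[ |A||B|^2\sum_{\xi}\omega(\xi)|\hat\mu(c\xi)|^2. \]
If the conclusion fails for $c$, then Cauchy--Schwarz shows that this number is at least $q^{-3\epsilon}|A||B|^2$. Suppose that such $c$ have $\nu$-measure exceeding $q^{-\epsilon}$. Then $\sum_{\xi}\omega(\xi)\hat\lambda(\xi)\ge q^{-4\epsilon}$, and Jensen's inequality gives
\[ q^{-8k\epsilon}\le\sum_{\xi}\omega(\xi)\hat\lambda(\xi)^{2k}\le q^{\alpha-u}. \]
This is impossible if $\epsilon<(u-\alpha)/(8k)$. \qed

\subsection{Proof of Corollary \ref{kloosterman}} Let $d\mid q$, and let $J$ be a finite set of integers coprime to $q$. Denote by $E_d(J)$ the number of solutions to
\[ \bar x_1+\bar x_2\equiv\bar x_3+\bar x_4\pmod d,\qquad x_1,\ldots,x_4\in J. \]
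The next lemma uses a lifting argument of the kind employed for prime moduli in \cite{CG,BG1}.

\begin{lemma}\label{energy} If $J$ lies in an interval of $N\le d^{1/3}$ integers, then $E_d(J)\lesssim N^2$. \end{lemma}

\begin{proof} Write $x_i=x_0+y_i$ with $0\le y_i<N$. For $c\in\Z_d$, let $R(c)$ be the number of solutions to $\bar x_1+\bar x_2\equiv c$. Thus $E_d(J)=\sum_cR(c)^2$ and $\sum_cR(c)\le N^2$. For these solutions, $cy_1y_2+(cx_0-1)(y_1+y_2)$ is constant modulo $d$.

The vector $(c,cx_0-1)$ has order $d$ in $\Z_d^2$, so the integer vectors congruent to its multiples form a lattice of determinant $d$. By Minkowski's theorem, this lattice contains $(u,v)\ne(0,0)$ with $|u|\le(d/N)^{1/2}$ and $|v|\le(dN)^{1/2}$. The integer $uy_1y_2+v(y_1+y_2)$ is then constant modulo $d$, and its absolute value is at most $3(dN^3)^{1/2}\le3d$. So it takes at most $7$ values $w$.

Suppose that $u\ne0$. Then $(uy_1+v)(uy_2+v)=uw+v^2$. If the right-hand side is non-zero, the divisor bound leaves $\lesssim1$ solutions. If it is zero, one of $y_1,y_2$ equals $-v/u$, and the congruence determines the other. Hence $R(c)\lesssim1$, and such $c$ contribute $\lesssim N^2$ in total.

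Suppose that $u=0$. Then $x_1+x_2$ takes at most $7$ values. By Cauchy--Schwarz, such $c$ contribute at most $7$ times the number of solutions with $x_1+x_2=x_3+x_4=:S$. For these solutions,
\[ S(x_1x_2-x_3x_4)\equiv0\pmod d\quad\text{and}\quad x_1x_2-x_3x_4=(x_1-x_3)(x_4-x_1). \]
So either $\{x_1,x_2\}=\{x_3,x_4\}$, or $(S,d)>d/N^2\ge N$. The first case gives at most $2N^2$ solutions. In the second case, note that $S$ ranges over fewer than $2N$ consecutive integers. By the divisor bound there are $\lesssim1$ possible values of $S$, and each gives at most $N^2$ solutions. \end{proof}

The quantity $E_d(J)^{1/4}$ is the $L^4$ norm of an exponential sum over $J$, so it is subadditive under disjoint unions. Cutting $I_j$ into intervals of at most $d^{1/3}$ integers, we deduce that
\[ E_d(J_j)\lesssim N_j^4\max\{N_j^{-2},d^{-2/3}\}\le N_j^4\,d^{-2s_j},\qquad d\mid q. \]
Also $|J_j|\gtrsim N_j$, by inclusion--exclusion and the divisor bound.

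Let $\mu_j$ be the law of $\bar x$ for uniform $x\in J_j$, and put $\nu_j=(\mu_j*\mu_j^-)^{*2}$. Since $\hat\nu_j\ge0$,
\[ \nu_j(x+d\Z_q)\le\nu_j(d\Z_q)=E_d(J_j)/|J_j|^4\lesssim d^{-2s_j}. \]
Thus $\nu_j$ is $2s_j$-Frostman, and $2s_1+\ldots+2s_n>1$. Apply \eqref{box} twice, the first time with weights obtained by averaging the $f_j$ over residue classes modulo $q$. This bounds the $4^n$th power of the normalised Kloosterman sum by the sum \eqref{mainIneq} for $\nu_1,\ldots,\nu_n$. Theorem \ref{main} completes the proof. \qed

\end{document}
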